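\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}

\title{Quasi-Frobenius groups and the $A_1$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
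\begin{abstract}
Nous d\'emontrons la conjecture $A_1$ de Deloro et Wiscons. Plus g\'en\'eralement, un groupe connexe de rang de Morley fini contenant un groupe de Klein autocentralisant est un $\PGL_2$ sur un anneau local, ce qui \'elimine la configuration $\mathrm{CiBo}_2$. Nous traitons aussi les groupes de Frobenius de type impair \`a compl\'ement ab\'elien et l'identification o-minimale de $\SO_3$.

\begin{center}\textbf{Abstract}\end{center}
We prove the $A_1$-conjecture of Deloro and Wiscons: a connected quasi-Frobenius group of finite Morley rank, of odd type and even degree, is $\PGL_2(K)$. More generally, a connected group of finite Morley rank with a self-centralising four-group is $\PGL_2$ over a local ring. This eliminates the configuration $\mathrm{CiBo}_2$. The proof builds the adjoint module from the geometry of involutions. We also show that connected Frobenius groups of odd type with abelian complement split, and we remove the nilpotence hypothesis from Zamour's o-minimal identification of $\SO_3$.
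\end{abstract}

\section{Introduction}

The Cherlin--Zilber conjecture predicts that infinite simple groups of finite Morley rank (\emph{ranked} groups) are algebraic. Even the smallest case, $\PGL_2(K)$, is hard to recognise. The usual method finds the field inside a non-nilpotent Borel subgroup, and it breaks down when the centraliser of an involution is already maximal among soluble subgroups. The compact form $\SO_3(\mathbb R)$ suggests another source for the field, since its involutions form a projective plane. In $\PGL_2(K)$ this geometry exists only generically. We show that the generic geometry is enough. Our general references are \cite{BN} and \cite{Poi}.

We use the terminology of Zamour \cite{Zam}.

\begin{definition}
A pair $C<G$ is a \emph{quasi-Frobenius group} if $C$ has finite index in $N_G(C)$ and is TI, that is, $C\cap C^g=1$ for $g\notin N_G(C)$. The index $[N_G(C):C]$ is the \emph{degree}. In degree one we have a \emph{Frobenius group}.
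\end{definition}

A \emph{translation} is a product of two involutions. A ranked group has \emph{odd type} if it has involutions but no infinite elementary abelian $2$-subgroup.

\begin{conjecture}[$A_1$-conjecture, \cite{DW}]\label{conj}
Let $C<G$ be a connected ranked quasi-Frobenius group of odd type and even degree, with $C$ definable. Then $G\simeq\PGL_2(K)$ for an algebraically closed field $K$ of characteristic not $2$.
\end{conjecture}

Deloro and Wiscons determined the $2$-structure of such a group and showed that the conjugates of $C$ miss some translation. Zamour proved the conjecture when the Borel subgroups are generous, and in fact whenever $C$ is not a Borel subgroup \cite[Th\'eor\`eme 1.0.6 and \S4.6]{Zam}. Alt\i nel, Corredor and Deloro \cite{ACD} simplified and extended his argument and showed that $\rk G=3\rk C$. The case where $C$ is a Borel subgroup remained open.

\begin{theorem}\label{A1}
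Conjecture \ref{conj} holds.
\end{theorem}

The TI hypothesis is needed only to exclude nilpotent elements from the coordinate ring. Our main result dispenses with it, and with any assumption of type, simplicity or minimality. It is a ranked counterpart of the theorems of Brauer--Suzuki--Wall \cite{BSW} and Gorenstein--Walter \cite{GW}.

\begin{theorem}\label{main}
Let $G$ be a connected ranked group containing a four-group $V$ with $C_G(V)=V$. Then $G$ is definably isomorphic to $\PGL_2(R)$, where $R$ is an interpretable commutative Artinian local ring whose residue field is algebraically closed of characteristic not $2$. Conversely, for every ranked ring $R$ of this kind, $\PGL_2(R)$ is connected and has a self-centralising four-group.
\end{theorem}

The study of minimal simple groups of odd type, begun in \cite{CJ} and extended to $N_\circ^\circ$-groups in \cite{DJ}, left three non-algebraic configurations with involutions, called $\mathrm{CiBo}_1$, $\mathrm{CiBo}_2$ and $\mathrm{CiBo}_3$. The second was the motivation for Conjecture \ref{conj}, although its definition does not include the TI property.

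\begin{corollary}\label{cibo}
The configuration $\mathrm{CiBo}_2$ does not exist. In particular, a minimal connected simple ranked group with the Sylow $2$-subgroups of $\PGL_2(\mathbb C)$ is isomorphic to some $\PGL_2(K)$.
\end{corollary}

In odd degree, a connected ranked quasi-Frobenius group of odd type is a Frobenius group \cite[Theorem B]{ACD}, and is conjectured to split. For nilpotent complements, this is known if Borel subgroups are generous \cite[Th\'eor\`eme 1.0.7]{Zam}, or if no bad field of characteristic $0$ is interpretable \cite{CT}. For abelian complements we need neither assumption.

\begin{theorem}\label{abelian}
Let $C<G$ be a connected ranked quasi-Frobenius group of odd type, with $C$ definable and abelian. Then either $G\simeq\PGL_2(K)$, or $G=A\rtimes C$ with $A$ definable and abelian.
\end{theorem}

Finally, we sharpen \cite[Th\'eor\`eme 1.0.5]{Zam}, which identifies $G/Z(G)$ in the o-minimal setting when $C$ is nilpotent and its conjugates cover the translations and the $2$-elements. (A separate study of the o-minimal case is announced in \cite{ACD}.)

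\begin{theorem}\label{omin}
Let $C<G$ be a quasi-Frobenius group, with $C$ and $G$ definable and definably connected in an o-minimal structure. If $C$ contains an involution and $\bigcup_G C^g$ contains all translations, then $G\simeq\SO_3(R)$ for a real closed field $R$.
\end{theorem}

We prove Theorem \ref{omin} in \S2 and the other results, independently, in \S3.

Here is the idea behind Theorem \ref{main}. As in \cite{DW}, regard $G$ as a three-dimensional space whose planes are the translates of the set $I$ of involutions. Take $I$ as the plane at infinity and $1$ as the origin. The parallelogram rule then defines a sum of two generic elements, which turns out to be associative. The Weil--Hrushovski theorem converts it into an abelian group. Conjugation fixes both $I$ and $1$, so this group is a $G$-module. For $\SO_3$, the construction is the classical Cayley transform from the group to its Lie algebra.

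\section{The o-minimal case}

Zamour's argument \cite[\S2]{Zam} depends on an axiom $(A_5)$, whose validity in o-minimal structures he leaves open. It always holds.

\begin{lemma}\label{A5}
Let $H$ be a definably connected group in an o-minimal structure, and $\alpha$ a definable involutive automorphism with finitely many fixed points. Then $H$ is abelian and $\alpha$ inverts it.
\end{lemma}
\begin{proof}
The set $X=\{h^{-1}\alpha(h):h\in H\}$ is inverted by $\alpha$ and has dimension $\dim H$. So it has interior in the group topology of \cite{Pil}. It is the orbit of $1$ under the homeomorphisms $x\mapsto h^{-1}x\alpha(h)$, hence is open. Choose a definable neighbourhood $U$ of $1$ with $UU\subseteq X$. For $x,y\in U$ we have $(xy)^{-1}=\alpha(xy)=x^{-1}y^{-1}$, so $x$ and $y$ commute. A definable subgroup containing $U$ has full dimension and therefore equals $H$. Apply this to $C_H(U)$, then to $Z(H)$, and then to the subgroup of inverted elements.
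\end{proof}

\begin{notation}
In any group, $I$ is the set of involutions. For $a,b\in I$ we write $a\perp b$ if $a$ and $b$ are distinct and commute, and we put $a^\perp=\{b\in I:b\perp a\}$.
\end{notation}

\begin{fact}[Bachmann; {\cite[8.15]{BN}}]\label{bachmann}
Suppose that $I$ is the point set of a projective plane in which three points are collinear exactly when their product is an involution. Then $\langle I\rangle=I\cdot I\simeq\SO_3(K,f)$, for an interpretable field $K$ coordinatising the plane and an anisotropic quadratic form $f$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{omin}]
We follow \cite[\S2]{Zam}. Let $\Gamma=\bigcup_G C^g$. For $1\ne x\in\Gamma$, let $C_x$ be the conjugate of $C$ containing $x$. It contains $C_G(x)^\circ$ and is normalised by every element centralising or inverting $x$. By Lemma \ref{A5}, an involution of $\Gamma$ inverts every conjugate of $C$ which it normalises and does not belong to.

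Let $i\in C$ be an involution, and $j\notin C$ a conjugate of $i$. Both normalise $C_{ij}$. Neither lies in it, for otherwise both would. So $C$ is abelian and is inverted by some involution $a\in\Gamma\setminus C$. It has finitely many involutions \cite{Str}, so it is $2$-divisible. If $k\neq i$ is any involution, then either $i,k\in C_{ik}$, or $i$ inverts $C_{ik}$ and $k\in iC_{ik}$ is conjugate to $i$. Thus $I\subseteq\Gamma$. Every involution of $C$ commutes with $a$, and so inverts $C_a$. The three involutions of a four-group cannot all do this, so $i$ is the only involution of $C$.

It follows that for each $b\in I$, the set $b^\perp$ consists of the involutions inverting $C_b$. The product of two of these is a translation centralising $C_b$, and so lies in $C_b$. Hence $b^\perp$ is a coset of $C_b$. Distinct involutions $k,l$ lie in $b^\perp$ exactly when $b$ is the involution of $C_{kl}$. As $\perp$ is symmetric, the sets $b^\perp$ are the lines of a projective plane. For such $k,l,b$ and for $m\in I$, the product $klm$ is an involution exactly when $m\ne kl$ and $m$ inverts $kl$, that is, when $m\in b^\perp$.

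Fact \ref{bachmann} now applies. The subgroup $I\cdot I=\Gamma$ has dimension $\dim G$, so it is $G$. The infinite field $K$ lives on a line minus a point, so it is definable, and is real closed or algebraically closed \cite{Pil}. Since $f$ is anisotropic, $K$ is real closed and $f$ is definite.
\end{proof}

\begin{remark}
It is not enough that $G$ contain involutions, as in \cite[Conjecture 1.0.3(2)]{Zam}. The diagonal subgroup of $\mathrm{PSL}_2(\mathbb R)$ is connected, TI, and of index two in its normaliser. Its conjugates contain all translations, because a product of two distinct half-turns of the hyperbolic plane is hyperbolic.
\end{remark}

\section{The ranked case}

\subsection{Preliminaries}

We work in a saturated elementary extension and name a small model containing the data. Our conclusions descend, since the existence of a ring and an isomorphism defined by given formulas is a first-order statement. Definable includes interpretable. We write $\rk(a/B)$ for the Morley rank of a type, and use additivity of rank freely. Unless a base is specified, \emph{generic} and \emph{independent} refer to the named model. A generic element of a set such as $a^\perp$ is always taken generic over $a$ as well. A set of degree one has a unique generic type. The definable hull of $\langle x\rangle$ is $d(x)$.

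\begin{fact}\label{facts}
Let $G$ be a connected ranked group.
\begin{enumerate}
\item \cite{BN} A definable involutive automorphism of $G$ with finitely many fixed points inverts $G$. If it has no nontrivial fixed point, connectedness is unnecessary. A ranked group without involutions is uniquely $2$-divisible.
\item \cite{BN} The Sylow $2$-subgroups are conjugate, as are the maximal $2$-tori. The connected component of a Sylow $2$-subgroup is a central product of a $2$-torus and a definable connected nilpotent group of bounded exponent.
\item \cite{BC} In odd type, every involution lies in a $2$-torus. In any type, if $x\in G$ is generic, then $d(x)$ contains a maximal $2$-torus.
\item \cite{AB,Che} The centraliser of a $2$-torus is connected, and the union of its conjugates is generic in $G$.
\item \cite{BBC} If $G\ne1$, every element has infinite centraliser.
\end{enumerate}
\end{fact}

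\begin{fact}[{\cite[Proposition 1]{DW}, \cite[Theorem B]{ACD}}]\label{QF}
Let $C<G$ be a connected ranked quasi-Frobenius group of odd type, with $C$ definable. Then the involutions of $G$ are conjugate, $C$ contains a unique involution $i$, and $C=C_G(i)^\circ$. Either $N_G(C)=C$, or $N_G(C)=C\rtimes\langle j\rangle$ for an involution $j$ inverting $C$.
\end{fact}

\begin{fact}[Weil--Hrushovski; {\cite[Chapter 5]{Poi}}]\label{chunk}
In an $\omega$-stable theory, let $p$ be a stationary type and $*$ a definable operation on independent pairs of realisations of $p$. Suppose that $x*y$ realises $p$, that each of $x,y,x*y$ is definable over the other two, and that $*$ is associative on independent triples. Then there are a definable connected group $M$ and a definable bijection $\varphi$ from $p$ onto the generic type of $M$ such that $\varphi(x*y)=\varphi(x)\varphi(y)$ for independent $x,y$.
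\end{fact}

Recall also that a definable permutation $\alpha$ of the generic type of $M$ which respects products of independent elements extends uniquely to a definable automorphism. The extension is $m\mapsto\alpha(mm')\alpha(m')^{-1}$, for $m'$ generic over $m$ and the parameters of $\alpha$. It is therefore uniform in those parameters.

\subsection{General results}

\begin{lemma}\label{structure}
Let $V=\{1,i,j,k\}$ be a four-group in a connected ranked group $G$. Assume either that $C_G(V)=V$, or that $C_G(V)$ is finite and $G$ has odd type and Pr\"ufer $2$-rank one. Put $C=C_G(i)^\circ$.

Then $C$ is infinite, abelian, $2$-divisible and inverted by $j$, and $i$ is its only involution. We have $N_G(C)=C_G(i)=C\rtimes\langle j\rangle$ and $C_G(V)=V$. All involutions of $G$ are conjugate, and $\bigcup_G C^g$ is generic.
\end{lemma}
\begin{proof}
If $G$ were not of odd type, then by Fact \ref{facts}(2) the group $V$ would normalise an infinite elementary abelian $2$-group, in which it would have infinite centraliser. So $G$ has odd type, and $i$ lies in a maximal $2$-torus $T\le C$. Since $C_C(j)$ is finite, $j$ inverts $C$. Hence $C$ is abelian with finitely many involutions, so it is $2$-divisible and its $2$-torsion is $T$. As $C_G(T)$ is connected, $C=C_G(T)$.

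If $C_G(V)=V$, the involutions of $T$ lie in $V$, and $j,k$ invert $T$. So under either hypothesis $T\simeq\mathbb Z(2^\infty)$. It follows that $N_G(C)=C_G(i)$. The finite group $C_G(i)/C$ embeds in $\mathrm{Aut}(T)=\mathbb Z_2^\times$, so it has order two. Thus $C_G(i)=C\rtimes\langle j\rangle$ and $C_G(V)=V$. The rest follows from Fact \ref{facts}(2)--(4).
\end{proof}

\textit{Until the end of \S\ref{module}, $G$ is a connected ranked group with a self-centralising four-group $V=\{1,i,j,k\}$.}

\begin{notation}
For $a\in I$ put $C_a=C_G(a)^\circ$, and let $n=\rk C_a$. Call $x\in G$ \emph{regular} if $C_G(x)=C_a$ for some $a\in I$, and then put $\sigma(x)=a$. If $a,b\in I$ and $ab$ is regular, put $a\times b=\sigma(ab)$.
\end{notation}

By Lemma \ref{structure}, $a^\perp=C_G(a)\setminus C_a$ is a coset of $C_a$ and a single $C_a$-conjugacy class. The elements inverting a regular element $x$ are exactly those of $\sigma(x)^\perp$. When defined, $a\times b=b\times a$ is the unique involution perpendicular to both $a$ and $b$.

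The rank formula below is known for quasi-Frobenius groups and for $\mathrm{CiBo}_2$ \cite{ACD,DJ}. The square root argument in its proof comes from \cite{BBC}.

\begin{lemma}\label{generic}
We have $\rk I=2n$ and $\rk G=3n$. Moreover:
\begin{itemize}
\item[(R)] An element $x$ is generic in $G$ if and only if it is generic in $C_a$ for some generic $a\in I$. It is then regular, with $\sigma(x)=a$.
\item[(P)] Involutions $a,b$ are independent and generic if and only if, for some generic $u\in I$, they are generic in $u^\perp$ and independent over $u$. Then $ab$ is generic in $G$ and $u=a\times b$.
\item[(F)] If $a\in I$ is generic over $B$ and $b$ is generic in $a^\perp$ over $Ba$, then the same holds with $a$ and $b$ exchanged. We call $(a,b)$ a generic flag over $B$.
\end{itemize}
\end{lemma}
\begin{proof}
The set $\{(a,x):a\in I,\ x\in C_a\}$ has rank $\rk G$ and degree one, and it projects onto a generic subset of $G$. So for its generic element $(a,x)$, the element $x$ is generic in $G$ and has finite fibre. Then $C_G(x)^\circ$ centralises $a$, whence $C_G(x)^\circ=C_a$ and $C_G(x)\le C_G(a)$. Since $x^2\ne1$, we get (R). The perpendicular pairs form a symmetric relation which is a single $G$-orbit, hence of degree one. This gives (F).

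Let $u$ be generic, and $a,b$ independent generic elements of $u^\perp$. By (R), $ab$ is generic and $u=\sigma(ab)$, so
\begin{equation}\label{pair}
\rk(a,b)=\rk I+2n.
\end{equation}
Thus $\rk I\ge2n>n$, and independent generic involutions do not commute.

Now take $a\in I$ generic, $v\in a^\perp$, and $g\in G$ generic over $a,v$. Then $b=g^{-1}ag$ is generic over $a$. Suppose that $d(ab)$ has no involution. The unique square root $h$ of $ab$ in $d(ab)$ lies in $\dcl(a,b)$, and $h^{-1}ah=ah^2=b$. So $gh^{-1}\in C_G(a)$. The element $vg$ has the same type as $g$ over $a$, and yields the same $b$ and $h$. Hence $gh^{-1}\in C_a$ if and only if $vgh^{-1}\in C_a$, which is absurd.

So $d(ab)$ contains an involution, which is perpendicular to $a$ and $b$. This gives $2\rk I\le\rk I+2n$. Therefore $\rk I=2n$ and $\rk G=3n$, and the pair in \eqref{pair} realises the generic type of $I\times I$. This proves (P).
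\end{proof}

The next lemma provides Euler angles and a polar decomposition.

\begin{lemma}\label{euler}
Let $a\perp b$, and let $x\in G$ be generic over $a$.
\begin{enumerate}
\item We have $x\in C_aC_bC_a$. Consequently $G=\langle C_a,C_b\rangle$.
\item If $a$ is generic, there is a regular $c\in C_a$ with $x\in Ic$ and $x\in\acl(c,\sigma(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The pair $(a,xax^{-1})$ is conjugate to a generic pair, so it has a common perpendicular $u$. Choose $c\in C_a$ with $cuc^{-1}=b$. Both $a$ and $(cx)a(cx)^{-1}$ lie in $b^\perp$, so they are conjugate under $C_b$. Thus $cx\in C_bC_G(a)=C_b\langle b\rangle C_a=C_bC_a$.

(2) Write $x=c_1hc_2$ as in (1). Then $x=tc$ with $t=c_1(ha)c_1^{-1}\in I$ and $c=c_1ac_2\in C_a$. Since $\rk(x/a)=3n$, the pair $(t,c)$ is generic in $I\times C_a$ over $a$, and $c\in\acl(x,a)$. By (R), $\sigma(c)=a$ and $(t,c)$ is generic in $I\times G$. Then so is $(t,x)$. Hence $(x,c)=(tc,c)$ and $(c,x)=(tx,x)$ have the same type. From $c\in\acl(x,\sigma(c))$ we obtain $x\in\acl(c,\sigma(x))$.
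\end{proof}

\subsection{In search of an addition}

Let $x,y\in G$ be independent and generic. Put
\[
e=\sigma(x),\quad f=\sigma(y),\quad u=e\times f,\quad p=\sigma(xf),\quad q=\sigma(ye).
\]
These are defined, because $xf$ and $ye$ are generic. The coset
\[
L(x,f)=C_G(xf)\,x
\]
contains $x$ and $f$. We think of it as the line through $x$ parallel to the line joining $1$ and $y$.

\begin{lemma}\label{sum}
The involutions $p,q$ are independent and generic. Put
\[
s=p\times q,\qquad w=x\oplus y=su.
\]
Then $x\oplus y=y\oplus x$, and:
\begin{enumerate}
\item $e,f,s$ are independent and generic, and $\dcl(x,y)=\dcl(e,f,s)$;
\item $w$ is a generic element of $L(x,f)$ over $(x,f)$;
\item $w$ is generic in $G$, $\sigma(w)\perp u$, and each of $x,y,w$ is definable over the other two. In particular they are pairwise independent.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x'=xu\in e^\perp$, $e'=eu$ and $f'=fu$. Multiplication by $u$ permutes $u^\perp$. So by (P), both $(e,f')$ and $(e',f')$ are generic pairs with common perpendicular $u$, and both are interdefinable with $(e,f)$.

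The element $x'$ is generic in $e^\perp$ over $(e,f')$. By (F), $x'$ is generic over $f'$, and $e$ is generic in $x'^\perp$ over $(x',f')$. Since $x'f'=xf$, we have $p=x'\times f'$. This is generic in $x'^\perp$ by (P) and (F). Thus $p,e$ are independent generic elements of $x'^\perp$, and (P) gives $x'=p\times e$. So $x$ and $p$ are interdefinable over $(e,f)$. By symmetry, so are $y$ and $q$.

It follows that $\rk(p,f',q,e')=6n$, so $(p,f')$ and $(q,e')$ are independent generic flags. Hence $p,q$ are independent and generic, and $s$ is defined. The definition of $w$ is symmetric in $x$ and $y$. Moreover $s$ is generic in $p^\perp$, and $f'$ is generic in $p^\perp$ over $(p,q)$. So $p=s\times f'$ by (P), and likewise $q=s\times e'$. Thus $\dcl(x,y)=\dcl(e,f,s)$, and (1) follows by counting ranks.

By (1), $\rk(s/x,f)=\rk(y/x,f)=n$. So $s$ is generic in $p^\perp$ over $(x,f)$. Since $x'\in p^\perp$ is definable over $(x,f)$, the element $wx^{-1}=sx'$ is generic in $C_p=C_G(xf)$ over $(x,f)$. This proves (2), and shows that $p=\sigma(wx^{-1})$.

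As $s,u$ are independent and generic, $w$ is generic and $\sigma(w)=s\times u$. By (1), $\sigma(w)$ and $e$ are independent generic elements of $u^\perp$, so $u=\sigma(w)\times\sigma(x)$. Therefore $u$, $s=wu$ and $p$ lie in $\dcl(x,w)$. Finally, $u$ is generic in $f'^\perp$, and $p$ is generic in $f'^\perp$ over $(e,f)$, so $f'=u\times p$. Hence $e,f,s$, and with them $y$, lie in $\dcl(x,w)$. By symmetry $x\in\dcl(y,w)$.
\end{proof}

For $c\in C_a$, the plane $Ic$ contains the line at infinity $a^\perp$. It is therefore stable under moving in a direction on that line:

\begin{lemma}\label{parallel}
Let $x,y$ be independent and generic. Let $a\perp\sigma(y)$ and $c\in C_a$ be arbitrary. If $x\in Ic$, then $x\oplus y\in Ic$.
\end{lemma}
\begin{proof}
Both $xc^{-1}$ and $fc^{-1}$ are involutions, and $(xc^{-1})(fc^{-1})^{-1}=xf$. So $xc^{-1}$ inverts $xf$ and lies in $p^\perp$. Then $L(x,f)c^{-1}=C_pxc^{-1}=p^\perp\subseteq I$. Apply Lemma \ref{sum}(2).
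\end{proof}

\begin{proposition}\label{assoc}
If $x_1,x_2,x_3$ are independent and generic, then
\[(x_1\oplus x_2)\oplus x_3=x_1\oplus(x_2\oplus x_3).\]
\end{proposition}
\begin{proof}
We exhibit three planes which contain both sides and have only one common point. Put $e_r=\sigma(x_r)$ and
\[
a_1=e_2\times e_3,\qquad a_2=e_3\times e_1,\qquad a_3=e_1\times e_2.
\]
Over $e_1$, the involutions $a_2,a_3$ are independent and generic in $e_1^\perp$, so $e_1=a_2\times a_3$. Likewise $e_2,e_3\in\dcl(a_1,a_2,a_3)$.

Each $a_r$ is generic and independent of $x_r$. Lemma \ref{euler}(2) gives $c_r$ with $\sigma(c_r)=a_r$, $x_r\in Ic_r$ and $x_r\in\acl(c_r,e_r)$. So $(x_1,x_2,x_3)$ is algebraic over $(c_1,c_2,c_3)$. By rank, $c_1,c_2,c_3$ are independent and generic in $G$, and hence so are $c_1c_2^{-1}$ and $c_1c_3^{-1}$. If $t\in Ic_1\cap Ic_2\cap Ic_3$, then the involution $tc_1^{-1}$ inverts these two elements, so
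\[
tc_1^{-1}=\sigma(c_1c_2^{-1})\times\sigma(c_1c_3^{-1}).
\]
Thus the three planes have at most one common point.

Let $t=(x_1\oplus x_2)\oplus x_3$. Since $a_1\perp e_2,e_3$, two applications of Lemma \ref{parallel} give $t\in Ic_1$. By commutativity we also get $t\in Ic_2$. Next, $a_3\perp\sigma(x_1\oplus x_2)$ by Lemma \ref{sum}(3), so $t=x_3\oplus(x_1\oplus x_2)\in Ic_3$. Permuting the indices, $(x_2\oplus x_3)\oplus x_1$ lies in the same three planes.
\end{proof}

\subsection{The adjoint module}\label{module}

Fact \ref{chunk} now provides a definable connected group $(M,+)$ of rank $3n$ and a definable bijection $\varphi$ between the generic types of $G$ and $M$, with
\[
\varphi(x\oplus y)=\varphi(x)+\varphi(y).
\]
We add their parameters to the base. Independent generic elements of $M$ commute, so $M$ is abelian.

The formula defining $\oplus$ commutes with conjugation. So $G$ acts definably on $M$ by automorphisms, with
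\begin{equation}\label{equiv}
g\cdot\varphi(x)=\varphi(gxg^{-1})
\end{equation}
for $x$ generic over $g$. In fact \eqref{equiv} holds \emph{whenever $x$ and $gxg^{-1}$ are both generic}. Indeed, for $h$ generic over $(g,x)$, the case already known gives
\[
h\cdot\varphi(gxg^{-1})=\varphi(hgxg^{-1}h^{-1})=hg\cdot\varphi(x).
\]

In the notation of Lemma \ref{sum}, $u$ inverts $x$, $y$ and $x\oplus y$. Hence $x^{-1}\oplus y^{-1}=(x\oplus y)^{-1}$. So there is a definable automorphism $\iota$ of $M$ with $\iota\varphi(x)=\varphi(x^{-1})$. It commutes with $G$, and $\iota^2=1$.

\begin{lemma}\label{lines}
There are definable connected subgroups $M_a\le M$ of rank $n$, for $a\in I$, with the following properties.
\begin{enumerate}
\item $gM_a=M_{gag^{-1}}$, and $\varphi(x)\in M_{\sigma(x)}$ for generic $x$.
\item $C_a$ centralises $M_a$, and every element of $a^\perp$ acts on $M_a$ as $\iota$.
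\item $M_e\cap M_f=0$ if $(e,f)$ is conjugate to a generic pair.
\item $P_u=\sum_{a\perp u}M_a$ is definable and connected of rank $2n$, for every $u\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x,y,f,w$ be as in Lemma \ref{sum}. The type $Y$ of $\varphi(y)$ over $f$ is stationary of rank $n$, since $y$ is generic in $C_f$. Both $w$ and $f$ lie in $L(x,f)$, so the regular element $wf$ lies in $C_G(xf)$. Therefore $L(w,f)=L(x,f)$. Take $t$ generic in this coset over $(x,y)$. By Lemma \ref{sum}(2), applied to $(x,y)$ and to $(w,y)$, and by uniqueness of the generic type of the coset, we can write
\[
t=x\oplus y_1=w\oplus y_2
\]
with $y_1,y_2$ generic in $C_f$. Each $y_r$ is interdefinable with $t$ over $(x,y)$, so it is generic in $C_f$ over $y$. Moreover $\varphi(y_1)=\varphi(y)+\varphi(y_2)$. Thus $Y$ is contained in its own stabiliser. It is therefore the generic type of a definable connected subgroup $M_f$ of rank $n$.

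By \eqref{equiv}, (1) and (2) hold for generic involutions. The formula in (1) then defines $M_a$ consistently for all $a\in I$, and both statements persist.

It suffices to prove (3) and (4) for $e,f,u$ as in Lemma \ref{sum}. Let $m\in M_e\cap M_f$, and take $(x,y)$ generic in $C_e\times C_f$ over $(e,f,m)$. The pairs $(\varphi(x),\varphi(y))$ and $(\varphi(x)+m,\varphi(y)-m)$ have the same type over $(e,f)$ and the same sum. But $x\in\dcl(e,f,x\oplus y)$ by Lemma \ref{sum}(1). So $m=0$.

By the same lemma, the generic elements of $M_e\oplus M_f$ are the $\varphi(su)$ with $s\in I$ generic over $(e,f)$. Given $c\in C_u$, take $s$ generic over $(e,f,c)$. Then $c\cdot\varphi(su)=\varphi(csc^{-1}u)$ is again of this form. So $C_u$ normalises $M_e\oplus M_f$. Since $C_u$ is transitive on $u^\perp$, we get $P_u=M_e\oplus M_f$.
\end{proof}

\begin{lemma}\label{decomp}
The group $M$ is uniquely $2$-divisible, $\iota=-1$, and
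\[M=M_i\oplus M_j\oplus M_k.\]
Moreover $P_k=M_i\oplus M_j$, and similarly for $P_i$ and $P_j$.
\end{lemma}
\begin{proof}
The group $M_i\cap M_j$ is centralised by $\langle C_i,C_j\rangle=G$. So it lies in every $M_a$, and is trivial by Lemma \ref{lines}(3). By rank, $P_k=M_i\oplus M_j$, and similarly for the other indices. The sum
\[
M_i+M_j+M_k=M_i+P_i=M_j+P_j
\]
is normalised by $C_i$ and $C_j$, hence by $G$. It contains every $M_a$, hence the generic elements of $M$. So it equals $M$.

Let $r=n-\rk((\iota-1)M_i)$, and consider the $G$-module $\overline M=M/(\iota-1)M$. Since $\rk((\iota-1)M)\le3(n-r)$, we have $\rk\overline M\ge3r$. By Lemma \ref{lines}(2), $V$ centralises $\overline M$. So does $G$, which is generated by the conjugates of $i$. Thus $M_i,M_j,M_k$ have the same image in $\overline M$, and $\rk\overline M\le r$. Hence $r=0$.

So $\iota-1$ is onto, on $M_i$ and on $M$. From $(\iota+1)(\iota-1)=0$ we get $\iota=-1$, and $M_i$ and $M$ are $2$-divisible. In particular $\{m\in M:4m=0\}$ is finite, and the connected group $G$ centralises it. As $j$ inverts $M_i$, the group $M_i$ has no element of order $4$. By divisibility it has none of order $2$.

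If $m_i+m_j+m_k=0$ with $m_a\in M_a$, applying $1+i$ gives $2m_i=0$. So $m_i=0$, and likewise $m_j=m_k=0$. The sum is direct, and $M$ has no involution.
\end{proof}

We can now find the coordinate ring. Its commutativity comes from the Euler decomposition, as in the classical treatment of the Gelfand pair $(\SO_3,\SO_2)$.

\begin{proposition}\label{ring}
There are a definable commutative ring $R$, connected of rank $n$ and with $2$ invertible, and a definable embedding $\rho:G\to\SO_3(R)$. Here $\SO_3$ refers to the sum of three squares, and $\rho(V)$ consists of diagonal matrices with entries $\pm1$.
\end{proposition}
\begin{proof}
Let $A=M_i$, and let $\pi=(1+i)/2$ be the projection of $M$ onto $A$. For $g\in G$ put $\lambda(g)=\pi g|_A\in\End(A)$. Then $\lambda(c_1gc_2)=\lambda(g)$ for $c_1,c_2\in C_i$. For $c\in C_j$ we have $ic=c^{-1}i$, so
\[
\lambda(c)=\tfrac12(c+c^{-1})|_A=\lambda(c^{-1}).
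\]
As $C_j$ is abelian, these endomorphisms generate a commutative ring $R_0$. Let $R\subseteq\End(A)$ be generated by $R_0$ and the inverses of the bijective elements of $R_0$. It is commutative and contains $1/2$.

Let $g$ be generic. By Lemma \ref{euler}, $g\in C_icC_i$ for some $c\in C_j$, and $c$ is generic in $C_j$ by rank. Hence
\begin{equation}\label{gelfand}
\lambda(g)=\lambda(c)=\lambda(g^{-1})\in R_0.
\end{equation}
Moreover $\lambda(g)$ is bijective. Indeed, if $\lambda(c)a=0$, then $ca\in P_j\cap\ker\pi=M_k$, and also $ca\in M_{cic^{-1}}$. Now $k\in j^\perp$, and $cic^{-1}$ is generic in $j^\perp$. By (P), conjugating $(k,cic^{-1})$ by an independent generic element of $G$ gives a generic pair. So $a=0$ by Lemma \ref{lines}(3). An injective definable endomorphism of the connected group $A$ is onto.

Choose $h_1=1,h_2,h_3$ in the base model, conjugating $i$ to $i,j,k$ respectively. Identify $A^3$ with $M$ by $(a_1,a_2,a_3)\mapsto\sum h_ra_r$. Then $g\in G$ acts by the matrix $\rho(g)$ with entries
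\[
g_{rt}=\lambda(h_r^{-1}gh_t).
\]
For generic $g$, \eqref{gelfand} shows that all entries lie in $R_0$ and that $\rho(g^{-1})$ is the transpose of $\rho(g)$. Every element of $G$ is a product of two generic elements, so $\rho(G)\le\mathrm O_3(R_0)$. By Lemma \ref{decomp}, $\rho(V)$ is as stated, with $\rho(i)=\diag(1,-1,-1)$. The conjugates of $i$ generate $G$, so $\rho(G)\le\SO_3(R)$. By \eqref{equiv}, $\ker\rho\le Z(G)$. This is trivial, since $Z(G)\le V$ and no involution is central.

It remains to see that $R$ is definable. On the definable set of those $g\in G$ for which $g_{11}$ is bijective, put $\theta(g)=g_{21}g_{11}^{-1}\in R$. Let $(a_1,a_2,a_3)$ be generic in $M$. It lies in $M_f$ for a generic $f\in I$, and $M_f=gA$ for some generic $g\in G$. So $a_2=\theta(g)a_1$. Thus the $a_1$-definable set of all elements $\theta(g)a_1$ is generic in $A$, and every element of $A$ has the form $(\theta(g)+\theta(h))a_1$.

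In particular $Ra_1=A$. As $R$ is commutative and acts faithfully, $r\mapsto ra_1$ is an additive isomorphism from $R$ to $A$. So $R$ is the uniformly definable family of endomorphisms $\theta(g)+\theta(h)$. It is therefore a definable ring, connected of rank $n$, and $\rho$ is definable.
\end{proof}

\subsection{Frobenius groups with abelian complement}

\textit{In this subsection, $C<G$ is a connected ranked Frobenius group of odd type, with $C$ definable and abelian.}

Let $i$ be the involution of $C$, so that $C=C_G(i)$. Put $c=\rk C$ and $m=\rk I$. For $\lambda\in C$ and $x=gig^{-1}\in I$, the element $\lambda_x=g\lambda g^{-1}$ does not depend on the choice of $g$.

We first recall the geometry studied in \cite{CT} and \cite[\S4.5]{Zam}. No nontrivial translation lies in a conjugate of $C$, since both its factors would lie there too. For distinct $x,y\in I$, the involution $x$ fixes no nontrivial element of $A=C_G(xy)$. So $A$ is abelian, inverted by $x$, uniquely $2$-divisible and infinite (Fact \ref{facts}). Its nontrivial elements are translations with centraliser $A$, so $A$ is TI. Call $\ell=Ax$, the set of involutions inverting $A$, a \emph{line}. Two involutions lie on exactly one line, and $A$ acts regularly on $\ell$ by conjugation. The group
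\[
H_\ell=\{\lambda\in C:\lambda_x\in N_G(A)\}
\]
does not depend on $x\in\ell$, and is unchanged when $\ell$ is conjugated. It is infinite. Otherwise $A$ would have finite index in $N_G(A)$, and the conjugates of $A$ and those of $C$ would form generic sets meeting only in $1$.

\begin{proposition}\label{split}
The group $G$ splits as $A\rtimes C$, with $A$ definable and abelian.
\end{proposition}
\begin{proof}
For a line $L$, let $[L]$ be its canonical parameter and $\rk L$ its rank as a set. Choose a line $\ell$ maximising
\[
\omega(L)=\rk([L])+3\rk L.
\]
Take $x$ generic in $\ell=Ax$, and $\lambda$ generic in $H_\ell^\circ$ over $(x,[\ell])$. Replace $(x,\ell)$ by its conjugate under an element generic over all these data. The preceding properties are preserved. In addition, $x$ is now generic in $I$ over $\lambda$, and $\rk(x,[\ell]/\lambda)$ is at least the rank of the $G$-orbit of $(x,\ell)$. Writing $k=\rk\ell$, $r=\rk H_\ell$ and $\Delta=\rk([\ell]/x)$, we obtain
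\begin{equation}\label{orbit}
\omega(\ell)=m+\Delta+2k,\qquad \rk([\ell]/x,\lambda)\ge c-r.
\end{equation}

\emph{Claim. Let $\mu\in H_\ell$ with $\mu^2\neq1$, and suppose that $x$ is generic over $\mu$. Then $\delta=\rk([\ell]/x,\mu)$ satisfies $2\delta\le\Delta$.}

Write endomorphisms of $A$ additively, and let $\theta(a)=\mu_x^{-1}a\mu_x$. Both $1-\theta$ and $1+\theta$ are injective, since $\mu_x$ and $x\mu_x$ are nontrivial elements of $C_G(x)$. For $y=axa^{-1}\in\ell$, with $1\ne a\in A$, put
\[
y^*=\mu_y^{-1}\mu_x\,x=\bigl((1-\theta)a\bigr)x\in\ell.
\]
Then $yy^*=(1+\theta)a\ne1$. So $y$ and $y^*$ determine $A$. Since $\mu_y$ also induces $\theta$, we get $x\in\dcl(\mu,y,y^*)$. Note that $y\mapsto y^*$ preserves the generic type of $A^\circ x$.

Let $\ell'=A'x$ be an independent copy of $\ell$ over $(x,\mu)$. Take $(y,z)$ generic in $A^\circ x\times A'^\circ x$ over $(x,\mu,[\ell],[\ell'])$, and define $z^*\in\ell'$ in the same way. Then
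\[
\rk(x,y,z/\mu)=m+2\delta+2k.
\]
The pairs $(y,z)$ and $(y^*,z^*)$ have the same type, so the lines $L$ and $L^*$ joining them have the same rank. Also $y^*z^*=\mu_y^{-1}\mu_z$, so $L^*$ is definable over $(\mu,y,z)$. Therefore
\[
\rk(x/\mu,y,z)\le\rk(y^*/\mu,y,z)\le\rk L.
\]
As $\rk(y,z)\le\rk([L])+2\rk L$, we get $m+2\delta+2k\le\omega(L)\le\omega(\ell)$. This proves the claim.

Apply the claim to $\mu=\lambda$. Computing $\rk([\ell],\lambda/x)$ in two ways gives $\Delta+r=\rk(\lambda)+\delta$. Together with \eqref{orbit}, this yields
\[
\Delta\ge2\delta\ge\Delta+c-\rk(\lambda).
\]
So $\lambda$ is generic in $C$. By Fact \ref{facts}(3), $H_\ell\ge d(\lambda)$ contains an element $\mu$ of order $4$. There are only finitely many such elements in $C$, so $\mu$ is algebraic, and the claim gives $2\Delta\le\Delta$. Thus $\Delta=0$, and $H_\ell=C$ by \eqref{orbit}.

The line $L$ through two independent generic involutions has $\omega(L)>2m$. Hence $2k>m$. The subgroup $B=A\rtimes C_G(x)$ then satisfies $\rk A+\rk B=2k+c>\rk G$, so every conjugate of $A$ meets $B$ nontrivially. Each element of $B\setminus A$ is conjugate into $C_G(x)$, because $1-\theta$ is bijective for the automorphism $\theta$ induced by any nontrivial element of $C_G(x)$. So all translations in $B$ lie in $A$. As $A$ is TI, it is normal in $G$. Hence $\ell=I$ and $G=A\rtimes C$.
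\end{proof}

\subsection{The classification theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Take $R$ and $\rho$ from Proposition \ref{ring}. Finitely generated ideals of $R$ are definable and connected, so they satisfy the ascending chain condition. Hence every ideal is definable, and $R$ is Artinian. Its finitely many residue fields are connected, hence infinite, hence algebraically closed by Macintyre's theorem \cite[Theorem 8.1]{BN}.

Since $2$ is invertible, a square root of $-1$ lifts through the nilpotent radical. So the determinant form on $2\times2$ matrices of trace zero is a sum of three squares. The adjoint representation, which is an isomorphism of group schemes $\PGL_2\simeq\SO_3$, gives over the semilocal ring $R$ a definable isomorphism
\[
\mathrm{GL}_2(R)/R^\times=\PGL_2(R)\simeq\SO_3(R).
\]
Reduction to the residue fields shows that $\mathrm{GL}_2(R)$ is generic in $R^4$ and that $R^\times$ is generic in $R$. So $\SO_3(R)$ is connected of rank $3n$, and $\rho$ is onto.

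If $\varepsilon\in R$ is idempotent, then $\diag(1,1-2\varepsilon,1-2\varepsilon)$ centralises $\rho(V)$, so $\varepsilon\in\{0,1\}$. An Artinian ring without nontrivial idempotents is local.

Conversely, let $R$ be a ranked ring as in the statement. It has a finite filtration by definable ideals with quotients isomorphic to the residue field, so it is connected. As above, $\PGL_2(R)\simeq\SO_3(R)$ is connected. An orthogonal matrix centralising the diagonal four-group is diagonal, with entries of square $1$. In a local ring with $2$ invertible, these entries are $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A1}]
With $i,j$ as in Fact \ref{QF}, we have $C_G(i)=C\rtimes\langle j\rangle$, so $\langle i,j\rangle$ is a self-centralising four-group. By Theorem \ref{main} we may take $G=\PGL_2(R)$. By conjugacy we may take $i=\diag(-1,1)$.

If $R$ is not a field, choose $\varepsilon\ne0$ with $\varepsilon^2=0$, and consider the classes of
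\[
x=\begin{pmatrix}1+\varepsilon&0\\0&1\end{pmatrix},\qquad
y=\begin{pmatrix}1&\varepsilon\\0&1\end{pmatrix}.
\]
The element $x$ centralises $i$ and $x^2\ne1$, so $1\neq x\in C$. Since $y$ centralises $x$ and $C$ is TI, $y$ normalises $C$, and hence centralises $i$. But $i$ inverts $y$, and $y^2\ne1$. So $R$ is a field.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cibo}]
By the main theorem of \cite{DJ}, a group of type $\mathrm{CiBo}_2$ is connected of odd type, Pr\"ufer $2$-rank one and $2$-rank two. For each involution $i$, the group $C_G(i)^\circ$ is an abelian Borel subgroup, inverted by every $j\perp i$. Thus $C_G(i,j)$ is finite. By Lemma \ref{structure} and Theorem \ref{main}, $G\simeq\PGL_2(R)$. In that group $C_G(i)^\circ$ is conjugate to the diagonal subgroup, which is properly contained in the connected soluble group of triangular matrices. This is a contradiction.

By the same theorem of \cite{DJ}, a minimal connected simple group of odd type, Pr\"ufer $2$-rank one and $2$-rank two is either $\PGL_2(K)$ or of type $\mathrm{CiBo}_2$. This gives the last assertion.
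\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
By Fact \ref{QF}, the degree is one or two. Apply Proposition \ref{split} in the first case and Theorem \ref{A1} in the second.
\end{proof}

To conclude, the classification of connected ranked quasi-Frobenius groups of odd type now reduces to Frobenius groups with non-abelian complement. We do not settle that case, nor $\mathrm{CiBo}_1$ and $\mathrm{CiBo}_3$. Our addition requires two generic involutions to have a common perpendicular, whereas a Frobenius group of odd type contains no four-group at all.

\end{document}
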